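\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[a4paper,top=3cm,bottom=3cm,left=2.5cm,right=2.5cm]{geometry}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\HFh}{\widehat{\mathit{HF}}}
\newcommand{\CFh}{\widehat{\mathit{CF}}}
\newcommand{\sst}{\mathfrak{t}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\pl}{pl}
\DeclareMathOperator{\sign}{sign}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{example}[equation]{Example}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

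\title[Free groups of string links]{Immersed concordances and free groups of topologically slice string links}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Smooth concordance classes of topologically slice string links with $n$ strands form a group. We prove that for every $n\ge 2$ this group contains a free group of infinite rank. Blowing up the double points of an immersed concordance lets us trade a knot tied into a string link for a number of full twists. Together with an opposite inequality, this reduces the $\tau$ invariant of certain closures of string links to the signature of two-bridge knots. As applications we find non-abelian free groups of topologically trivial elements in the homology cobordism group of homology cylinders and in the equivariant concordance group of strongly invertible knots.
\end{abstract}
\maketitle

\section{Introduction}

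\subsection{Overview}
String links with $n$ strands, taken up to smooth concordance, form a group $\CC(n)$ under stacking \cite{LD}. For $n=1$ this is the knot concordance group. The classes that become trivial when locally flat concordances are allowed form a normal subgroup $\TT(n)$, the group of \emph{topologically slice string links}. It measures the difference between the smooth and the topological category.

The group $\CC(n)$ is far from commutative when $n\ge2$. It contains the pure braid group, and Kuzbary \cite{Ku} proved that it remains non-abelian modulo the normal closure of pure braids. Di Prisa and Framba \cite{DF} proved that even $\CC(2)$ is not solvable. These facts are detected by Milnor's invariants, which are topological and vanish on $\TT(n)$. The known results on $\TT(n)$ concern abelian subgroups and quotients. Topologically slice knots give a large central subgroup, and Cha and Powell \cite{CP} found subgroups with abelianization of infinite rank in the successive quotients of the bipolar filtration of $\TT(n)$. They leave open a basic question: \emph{is $\TT(n)$ abelian, or at least solvable?} Our main result answers it for all $n\ge2$.

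\begin{theorem*}[Theorem~\ref{thm:main}]
For every $n\ge 2$ the group $\TT(n)$ contains a free group of infinite rank. The closure of a non-trivial element of this free group is not slice in any $\Z_2$-homology ball.
\end{theorem*}

Hence $\TT(n)$ is neither solvable nor amenable, and it satisfies no law. We know of no earlier construction of a non-abelian free subgroup even in the larger group $\CC(2)$.

The starting point of the proof is the construction of Borodzik and Gorsky \cite{BG}, which generalizes one of Borodzik and Livingston. They blow up the double points of an immersed concordance to get a definite cobordism, and they keep track of the framing, which changes by $4$ at each positive double point. They use this to compare the $H$-functions of two links. We use the change of framing for a different purpose, namely to convert knotting into twisting. This gives the right-hand inequality of the next result, in which $R(J,m)$ is the $m$-twisted satellite with pattern $R$ and companion $J$, and $U$ is the unknot.

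\begin{theorem*}[Theorem~\ref{thm:sandwich}]
Let $J$ be a knot with $\tau(J)\ge 2$. There is $N>0$ such that for every pattern $R$ of winding number zero
\[\tau(R(U,-1))\le\tau(R(J,0))\le\tau(R(U,-N)).\]
\end{theorem*}

It follows that, as far as $\tau$ can tell, suitable topologically slice string links behave like the generators of the pure braid group on three strands. The pure braid group on two strands is cyclic, so for $n=2$ we first pass to a branched cover. The covering link calculus used in that step is due to Cha and Kim \cite{CK}. The principle that knotting a band affects concordance invariants like twisting it goes back to Hedden \cite{He} and A.~Levine \cite{Le}. We compare our inequality with a related theorem of Lewark and Zibrowius \cite{LZ} in Section~\ref{sec:comparison}.

We give applications to two other groups. Cha, Friedl and Kim \cite{CFK} showed that the kernel of the map from the smooth to the topological homology cobordism group of homology cylinders contains an abelian group of infinite rank.

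\begin{theorem*}[Theorem~\ref{thm:cylinders}]
Let $\Sigma$ be a compact connected oriented surface with non-empty boundary, other than a disk, an annulus or a once-punctured torus. The kernel of $\HH^{\mathrm{smooth}}(\Sigma)\to\HH^{\mathrm{top}}(\Sigma)$ contains a free group of infinite rank.
\end{theorem*}

Sakuma's equivariant concordance group \cite{Sak} is not abelian by work of Di Prisa \cite{DP}, and not solvable by \cite{DF}. We strengthen both statements.

\begin{theorem*}[Theorem~\ref{thm:equivariant}]
The equivariant concordance group of directed strongly invertible knots contains a free group of infinite rank, all of whose elements are equivariantly topologically slice.
\end{theorem*}

\subsection{Structure of the paper}
Sections~\ref{sec:strings} and~\ref{sec:tau} collect what we need about string links and about the $\tau$ invariant. In Section~\ref{sec:four} we build two cobordisms between satellite knots and prove Theorem~\ref{thm:sandwich}. In Section~\ref{sec:plats} we use it to compute $\tau$ for a family of plat closures. The main theorem is proved in Section~\ref{sec:free}, and Section~\ref{sec:applications} contains the applications.

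\subsection{Notations and conventions}
Manifolds and maps are smooth unless we say otherwise. We write $I=[0,1]$ and $\Z_2=\Z/2\Z$, and Floer homology has $\Z_2$ coefficients. The reversed mirror image of a knot $J$ is $-J$, and $nJ$ is the $n$-fold connected sum, where $n\in\Z$. The right-handed trefoil has $\tau=1$ and signature $-2$. Products of string links are read from top to bottom.

\section{String links and their closures}\label{sec:strings}

\subsection{Concordance groups}
Fix points $p_1,\dots,p_n$ in the interior of $D^2$. An \emph{$n$-string link} is a union of $n$ disjoint properly embedded arcs in $D^2\times I$, the $i$-th of which joins $(p_i,0)$ to $(p_i,1)$. The trivial string link is denoted by $\one$. The reflection $\overline\sigma$ of a string link $\sigma$ in $D^2\times\{\frac12\}$ represents the inverse of $\sigma$ in $\CC(n)$.

Write $S^3$ as a union of two copies of $D^2\times I$. The \emph{closure} of $\sigma$ is the link consisting of $\sigma$ in one copy and $\one$ in the other.

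\begin{definition}
A string link is \emph{$\Z_2$-slice} if its closure bounds disjoint embedded disks in a $\Z_2$-homology ball with boundary $S^3$.
\end{definition}

Such a homology ball is a $\Z_2$-homology cobordism, relative to the boundary, between the two copies of $D^2\times I$. The disks form a concordance from $\sigma$ to $\one$ in this cobordism. Relative concordances of this kind can be stacked, composed and reversed. Therefore the $\Z_2$-slice string links form a normal subgroup of $\CC(n)$. Deleting strands preserves $\Z_2$-sliceness.

\subsection{Tying a knot along a disk}
Let $L$ be a link or a string link, and let $\Delta$ be an embedded disk whose interior meets $L$ transversally and whose boundary misses $L$. A thin ball $\Delta\times[-1,1]$ meets $L$ in parallel segments. Given a knot $J$ and $m\in\Z$, replace these segments by $m$-framed parallel copies of an arc knotted as $J$ inside that ball. We denote the result by $L(\Delta;J,m)$. The following properties are immediate.
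\begin{itemize}
\item $L(\Delta;U,m)$ arises from $L$ by $m$ right-handed full twists.
\item If $\Delta$ meets $L$ once, then $L(\Delta;J,m)$ is $L$ with a local knot tied into one strand. This local knot is $J$, up to orientation.
\item If $L$ is a knot in $S^3$, then $L(\Delta;J,m)$ is the $m$-twisted satellite of $J$ with pattern $L\subset S^3\setminus\partial\Delta$. Its winding number is $\Delta\cdot L$.
\item Tying $J$ and $J'$ with framing $0$ along two parallel copies of $\Delta$ is the same as tying $J\#J'$ along $\Delta$.
\end{itemize}

\begin{lemma}\label{lem:topslice}
If $J$ is topologically slice, then so is the string link $\one(\Delta;J,0)$. The concordance to $\one$ can be chosen to be a product outside a neighborhood of $\Delta$.
\end{lemma}
\begin{proof}
The knotted arc is concordant to the straight one by a locally flat concordance in $(\Delta\times[-1,1])\times I$. This concordance has a normal bundle \cite[Section 9.3]{FQ}, and the zero framings of its ends extend over it. Take parallel copies.
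\end{proof}

\subsection{Plat closures}
Let $p_1,p_2,p_3$ lie on a line, in this order. Let $\Delta_a$ and $\Delta_b$ be horizontal disks in $D^2\times I$ that are thin neighborhoods of the segments $[p_1,p_2]$ and $[p_2,p_3]$. Define $3$-string links
\[a(J,m)=\one(\Delta_a;J,m),\qquad b(J,m)=\one(\Delta_b;J,m),\qquad x=a(U,1),\qquad y=b(U,1).\]
Thus $x$ and $y$ are the squares of the two Artin generators of the braid group.

The \emph{plat closure} $\pl(\sigma)$ of a $3$-string link $\sigma$ is obtained by adding a vertical fourth strand, joining the strands $2$ to $3$ and $1$ to $4$ at the top, and joining $1$ to $2$ and $3$ to $4$ at the bottom. It is a knot. We orient it so that strands $1$ and $3$ go up and strand $2$ goes down. Its algebraic intersection number with $\Delta_a$ and with $\Delta_b$ is then zero. Twists in the first two strands can be undone at the bottom, so
\begin{equation}\label{eq:unknot}
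\pl(x^c)=U\qquad\text{for all }c\in\Z.
\end{equation}

\section{The $\tau$ invariant}\label{sec:tau}

\subsection{Inequalities for cobordisms}
We recall the properties of the invariant $\tau$ of Ozsv\'ath and Szab\'o.

\begin{theorem}[\cite{OS4}]\label{thm:OS}\
\begin{itemize}
\item[(a)] The invariant $\tau$ is additive under connected sum, does not depend on the orientation of the knot, and changes sign under mirroring.
\item[(b)] For an alternating knot, $\tau$ equals $-\frac12$ times the signature.
\item[(c)] Let $W$ be a cobordism from $S^3$ to $S^3$ with $b_1(W)=b_2^+(W)=0$. If $W$ contains an embedded annulus from $K_0$ to $K_1$ whose class in $H_2(W,\partial W;\mathbb{Q})$ is zero, then $\tau(K_1)\le\tau(K_0)$.
\end{itemize}
\end{theorem}

A knot $K$ in an integer homology sphere $Y$ filters $\CFh(Y)$. For a non-zero class $\beta\in\HFh(Y)$, let $\tau_\beta(K)$ be the lowest filtration level at which $\beta$ is represented. If $K$ lies in a ball, the filtered complex is the tensor product of $\CFh(Y)$ with the filtered complex of $K$ in $S^3$ \cite[Theorem 7.1]{OSk}. In that case
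\begin{equation}\label{eq:local}
\tau_\beta(K)=\tau(K)\qquad\text{for every }\beta\ne0.
\end{equation}
We will use the following special case of the relative adjunction inequality of Hedden and Raoux.

\begin{theorem}[{\cite[Theorem 1]{HR}}]\label{thm:HR}
Let $W$ be a cobordism from $S^3$ to an integer homology sphere $Y$. Suppose that for some Spin$^c$ structure $\sst$ the map $\widehat F_{W,\sst}$ sends the generator of $\HFh(S^3)$ to a class $\beta\neq0$. If $W$ contains an embedded annulus from $K_0\subset S^3$ to $K_1\subset Y$ whose class in $H_2(W,\partial W)$ is zero, then $\tau_\beta(K_1)\le\tau(K_0)$.
\end{theorem}

The next lemma, which is standard, provides cobordisms with $b_2^+=1$ to which this applies.

\begin{lemma}\label{lem:trace}
Let $W$ be the two-handle cobordism from $S^3$ to $S^3_1(J)$. If $\tau(J)\ge2$, then $\widehat F_{W,\sst}\ne0$ for some $\sst$.
\end{lemma}
\begin{proof}
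By the integer surgery formula \cite[Theorem 1.1 and Section 4]{OSi}, $\HFh(S^3_1(J))$ is the homology of the mapping cone of a map $\bigoplus_s\widehat A_s\to\bigoplus_s\widehat B_s$. Here $\widehat B_s=\CFh(S^3)$, and the components of the map are $\widehat v_s\colon\widehat A_s\to\widehat B_s$ and $\widehat h_s\colon\widehat A_s\to\widehat B_{s+1}$. The inclusion of $\widehat B_s$ into the cone induces $\widehat F_{W,\sst}$ for the $s$-th Spin$^c$ structure.

The map $\widehat v_s$ factors through the $s$-th filtration level, so it vanishes on homology for $s<\tau(J)$. By symmetry, $\widehat h_s$ vanishes on homology for $s>-\tau(J)$. Thus both maps into $\widehat B_0$, namely $\widehat v_0$ and $\widehat h_{-1}$, vanish on homology. The generator of $H_*(\widehat B_0)$ therefore survives in the cone.
\end{proof}

\subsection{The $\tau$ invariant of plat closures}

\begin{lemma}\label{lem:invariance}
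Let $\sigma$ be a $\Z_2$-slice $3$-string link. For all $3$-string links $\rho,\rho'$ we have $\tau(\pl(\rho\sigma\rho'))=\tau(\pl(\rho\rho'))$.
\end{lemma}
\begin{proof}
The two knots agree outside a ball, in which they are $\sigma$ and $\one$. Glue the relative concordance between $\sigma$ and $\one$ to the product concordance in the complementary ball. We get an annulus between the two knots in a $\Z_2$-homology cobordism from $S^3$ to $S^3$. Apply Theorem~\ref{thm:OS}(c) in both directions.
\end{proof}

\begin{lemma}\label{lem:twobridge}
For non-zero integers $c_1,\dots,c_{2g}$ we have
\[\tau\bigl(\pl(x^{c_1}y^{c_2}\cdots x^{c_{2g-1}}y^{c_{2g}})\bigr)=-\frac12\sum_{i=1}^{2g}\sign c_i.\]
\end{lemma}
\begin{proof}
This is a two-bridge knot, so it is alternating. It bounds a linear plumbing of $2g$ unknotted annuli with framings $c_1,\dots,c_{2g}$; see \cite[Chapter 12]{BZ}. The symmetrized Seifert matrix is tridiagonal, with diagonal entries $2c_i$ and adjacent entries $\pm1$. Diagonalizing it gives the entries $d_1=2c_1$ and $d_{i+1}=2c_{i+1}-1/d_i$. By induction $|d_i|>1$ and $\sign d_i=\sign c_i$. So the signature is $\sum\sign c_i$, and Theorem~\ref{thm:OS}(b) applies.
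\end{proof}

\section{Immersed concordances and four-manifolds}\label{sec:four}

Throughout this section $R\subset S^1\times D^2$ is a pattern of winding number zero.

\subsection{Blowing up the double points}
An \emph{immersed concordance} is a properly immersed annulus in $S^3\times I$ whose only singularities are transverse double points. A sequence of crossing changes gives an immersed concordance from $U$ to any knot $J$. By adding a local kink we may assume that it has at least one positive double point.

\begin{proposition}\label{prop:upper}
Suppose there is an immersed concordance from $U$ to $J$ with $u$ positive double points and any number of negative ones. Then
\[\tau(R(J,0))\le\tau(R(U,-4u)).\]
\end{proposition}
\begin{proof}
As in \cite[Section 5]{BG}, blow up every double point, so that $S^3\times I$ becomes a connected sum $W$ with copies of $\overline{\C P}{}^2$. The strict transform $F$ of the immersed concordance is an embedded annulus. It meets each exceptional sphere in two points. Their signs agree if the double point was positive, and are opposite otherwise. Hence the class of $F$ in $H_2(W,\partial W)\cong H_2(W)$ is $\sum\pm2[E_i]$, summed over the $u$ positive double points. Its square is $-4u$.

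A push-off of $F$ that induces the framing $m_0$ on $U$ and $m_1$ on $J$ has intersection number $-4u+m_1-m_0$ with $F$. So the normal bundle of $F$ has a trivialization with $m_0=-4u$ and $m_1=0$. Use it to identify a tubular neighborhood of $F$ with $(S^1\times D^2)\times I$. Then $R\times I$ is an embedded annulus in $W$ from $R(U,-4u)$ to $R(J,0)$. Its class is the winding number of $R$ times $[F]$, which is zero. Since $W$ is negative definite, Theorem~\ref{thm:OS}(c) gives the result.
\end{proof}

\subsection{The trace of a surgery}
A definite cobordism can only increase the framing, so the opposite inequality needs a different four-manifold. Sliding a satellite over a handle attached along its companion was used to bound $\tau$ by Roberts \cite{Ro}.

\begin{proposition}\label{prop:lower}
If $\tau(J)\ge2$, then $\tau(R(U,-1))\le\tau(R(J,0))$.
\end{proposition}
\begin{proof}
Let $V$ be a tubular neighborhood of $J$ containing $R(J,0)$. Let $J'$ be the $1$-framed longitude of $V$, pushed slightly out of $V$. Attach a two-handle along $J'$ with framing $1$. As $J'$ is isotopic to $J$, this gives the cobordism $W$ of Lemma~\ref{lem:trace}.

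In $S^3_1(J)$ the $1$-framed longitude of $V$ bounds a disk in the complement of $V$. The union of $V$ and a neighborhood of this disk is a ball, in which $V$ is an unknotted solid torus. The $0$-framed longitude of $J$ has framing $-1$ with respect to this unknotted solid torus. Thus $R(J,0)$ becomes a copy of $R(U,-1)$ lying in a ball in $S^3_1(J)$.

The product annulus $R(J,0)\times I\subset W$ joins these two knots. It is null-homologous, because $R(J,0)$ has linking number zero with $J'$. The claim now follows from Lemma~\ref{lem:trace}, Theorem~\ref{thm:HR} and \eqref{eq:local}.
\end{proof}

\begin{theorem}\label{thm:sandwich}
Let $J$ be a knot with $|\tau(J)|\ge2$. There is $N>0$ such that for every pattern $R$ of winding number zero
\begin{align*}
\tau(R(U,-1))&\le\tau(R(J,0))\le\tau(R(U,-N))&&\text{if }\tau(J)\ge2,\\
\tau(R(U,N))&\le\tau(R(J,0))\le\tau(R(U,1))&&\text{if }\tau(J)\le-2.
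\end{align*}
\end{theorem}
\begin{proof}
The first line combines Propositions~\ref{prop:upper} and~\ref{prop:lower}. The second line is the first one for the mirror images of $R$ and $J$.
\end{proof}

\section{Plat closures of knotted braids}\label{sec:plats}

The formula of Lemma~\ref{lem:twobridge} sees only the signs of the exponents. For this reason the two bounds in Theorem~\ref{thm:sandwich} will coincide.

\begin{definition}
A string link $a(J,m)$ or $b(J,m)$ is a \emph{block of sign $+1$} if either $J=U$ and $m<0$, or $m=0$ and $\tau(J)\ge2$. It is a \emph{block of sign $-1$} if either $J=U$ and $m>0$, or $m=0$ and $\tau(J)\le-2$. Blocks with $m=0$ are called \emph{knotted}.
\end{definition}

\begin{proposition}\label{prop:blocks}
Let $\sigma_1,\dots,\sigma_{2g}$ be blocks of signs $\varepsilon_1,\dots,\varepsilon_{2g}$, where $\sigma_i$ is of type $a$ for odd $i$ and of type $b$ for even $i$. Then
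\[\tau(\pl(\sigma_1\cdots\sigma_{2g}))=\frac12\sum_{i=1}^{2g}\varepsilon_i.\]
\end{proposition}
\begin{proof}
We use induction on the number of knotted blocks. If there are none, this is Lemma~\ref{lem:twobridge}.

Otherwise, let $\sigma_i$ be a knotted block, tied with the knot $J$ along the disk $\Delta$. Replace $\sigma_i$ by $\one$, and regard the plat closure of the resulting product as a pattern $R$ in $S^3\setminus\partial\Delta$. It has winding number zero, and $R(J,0)=\pl(\sigma_1\cdots\sigma_{2g})$. By Theorem~\ref{thm:sandwich}, $\tau(R(J,0))$ lies between $\tau(R(U,-\varepsilon_i))$ and $\tau(R(U,-\varepsilon_iN))$. Both of these knots are plat closures of products of blocks with the same signs $\varepsilon_1,\dots,\varepsilon_{2g}$ and with one knotted block fewer. By induction both have $\tau=\frac12\sum\varepsilon_j$.
\end{proof}

\begin{example}\label{ex:commute}
If $\tau(J)\ge2$, then $\pl(a(J,0)\,b(J,0))$ is a genus one knot with $\tau=1$. This case of Proposition~\ref{prop:blocks} is contained in A.~Levine's computation \cite{Le}. In the opposite order both knots can be pulled out at the ends, so $\pl(b(J,0)\,a(J,0))$ is the unknot. Hence $a(J,0)$ and $b(J,0)$ do not commute in $\CC(3)$.
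\end{example}

\section{Free groups of string links}\label{sec:free}

\subsection{The generators}
Regard $D^2$ as the unit disk in $\C$, and let the endpoints of $2$-string links lie over $0$ and $\frac12$. The segment $\{0\}\times I$ is called the \emph{axis}. A $2$-string link is \emph{axial} if its first strand is the axis. Products and reflections of axial string links are axial.

For $k=1,2$ consider the arc
\[\gamma_k(t)=\Bigl(\bigl(\tfrac12+t(1-t)\bigr)e^{2\pi ikt},\ \tfrac{1+t}3\Bigr)\in D^2\times I,\qquad t\in[0,1].\]
It starts on the second strand of $\one$, climbs while winding $k$ times around the axis, and ends on the second strand. It has no other points on $\one$. Extend $\gamma_k$ slightly at both ends and widen it to a thin strip $\Delta_k$ on which the projection to $D^2$ is an immersion. The disk $\Delta_k$ misses the axis and meets the second strand transversally in two points. For a knot $J$ define the axial string links
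\[A=\one(\Delta_1;J,0),\qquad B=\one(\Delta_2;J,0).\]
Their two strands have linking number zero. A word in $A$ and $B$ will be identified with the corresponding product of the string links $A$, $\overline A$, $B$, $\overline B$.

\subsection{Covering string links}\label{sec:cover}
The map $(z,t)\mapsto(z^8,t)$ is an $8$-fold cyclic cover of $D^2\times I$ by itself, branched along the axis. The preimages of $\frac12$ are the points $q_j=2^{-1/8}e^{2\pi ij/8}$, where $j\in\Z/8\Z$. For an axial string link $\sigma$, the preimage of the second strand is an $8$-string link. Let $\Phi(\sigma)$ consist of its three strands ending over $q_0$, $q_1$ and $q_3$. Clearly $\Phi$ commutes with products and with reflection.

Let $\gamma_k^j$ and $\Delta_k^j$ be the lifts of $\gamma_k$ and $\Delta_k$ that start over $q_j$. They end over $q_{j+k}$. The projections of $\gamma_1^0$ and $\gamma_2^1$ to $D^2$ are embedded arcs, from $q_0$ to $q_1$ and from $q_1$ to $q_3$, and they meet only at $q_1$. Identify $(D^2;q_0,q_1,q_3)$ with $(D^2;p_1,p_2,p_3)$, preserving the orientation, so that these arcs become isotopic to $[p_1,p_2]$ and $[p_2,p_3]$. In this way $\Phi(\sigma)$ is a $3$-string link.

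\begin{lemma}\label{lem:phiAB}
Up to local knots, $\Phi(A^n)=a(nJ,0)$ and $\Phi(B^n)=b(nJ,0)$ for all $n\in\Z$.
\end{lemma}
\begin{proof}
The ball in which $J$ is tied misses the axis, so it lifts to eight disjoint balls. Thus $\Phi(A)$ arises from $\one$ by tying $J$ along each of the eight disks $\Delta_1^j$, and $\Phi(B)$ by doing the same along the disks $\Delta_2^j$. A disk that meets none of the three strands has no effect, and a disk that meets them in one point adds a local knot.

The differences between distinct elements of $\{0,1,3\}$ are $\pm1,\pm2,\pm3$, and these are pairwise distinct modulo $8$. So for each $k$ exactly one lift meets the three strands in two points. It is $\Delta_1^0$ for $k=1$ and $\Delta_2^1$ for $k=2$. Each of these two disks is a graph over an embedded disk in $D^2$. A vertical isotopy, which preserves $\one$, makes it horizontal, and it is then $\Delta_a$ or $\Delta_b$ respectively. This proves the lemma for $n=1$.

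The reflection of $a(J,0)$ is $a(-J,0)$, and $a(J,0)\,a(J',0)=a(J\#J',0)$. The same holds for $b$. Local knots can be slid along their strands, so the general case follows.
\end{proof}

\begin{lemma}\label{lem:phislice}
If an axial string link $\sigma$ is $\Z_2$-slice, then so is $\Phi(\sigma)$.
\end{lemma}
\begin{proof}
Let the closure of $\sigma$ bound disjoint disks $D_1,D_2$ in a $\Z_2$-homology ball $X$, where $\partial D_1$ is the closure of the axis. After localizing at $2$, the group $H_1(X\setminus D_1)$ is free of rank one, generated by a meridian. So there is an $8$-fold cyclic cover $\widetilde X$ of $X$ branched along $D_1$. As its degree is a power of $2$, this cover is a $\Z_2$-homology ball; see \cite[Section 2]{CK}. Its boundary is $S^3$, because $\partial D_1$ is unknotted. The disk $D_2$ lifts to eight disjoint disks in $\widetilde X$, and three of them are bounded by the closure of $\Phi(\sigma)$.
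\end{proof}

\subsection{Proof of the main theorem}

\begin{theorem}\label{thm:free}
If $\tau(J)\ge2$, then no non-trivial reduced word in $A$ and $B$ is $\Z_2$-slice.
\end{theorem}
\begin{proof}
Suppose that a non-trivial reduced word $w$ is $\Z_2$-slice. The $\Z_2$-slice string links form a normal subgroup, so we may conjugate $w$ by a large power of $A$ and assume that
\[w=A^{n_1}B^{n_2}\cdots B^{n_{r-1}}A^{n_r},\]
where $r$ is odd and all $n_i$ are non-zero. For $c=\pm1$ consider the knot
\[K_c=\pl\bigl(x^c\,y\,\Phi(w)\,y^{-1}\bigr).\]
By Lemma~\ref{lem:phislice}, $\Phi(w)$ is $\Z_2$-slice. Lemma~\ref{lem:invariance} and \eqref{eq:unknot} then give
\begin{equation}\label{eq:zero}
\tau(K_c)=\tau(\pl(x^c))=0\qquad\text{for }c=\pm1.
\end{equation}

On the other hand, by Lemma~\ref{lem:phiAB} the knot $K_c$ is the connected sum of
\[\pl\bigl(x^c\cdot y\cdot a(n_1J,0)\cdot b(n_2J,0)\cdots a(n_rJ,0)\cdot y^{-1}\bigr)\]
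and a knot $K'$ that does not depend on $c$, namely the sum of all the local knots. Since $\tau(n_iJ)=n_i\tau(J)$, the product above consists of $r+3$ blocks, alternately of type $a$ and $b$. Their signs are $-c,\,-1,\,\sign n_1,\dots,\sign n_r,\,+1$. By Proposition~\ref{prop:blocks},
\[\tau(K_c)=\frac12\Bigl(-c+\sum_{i=1}^r\sign n_i\Bigr)+\tau(K').\]
So $\tau(K_{-1})-\tau(K_1)=1$, which contradicts \eqref{eq:zero}.
\end{proof}

From now on let $J=D\#D$, where $D$ is the positive untwisted Whitehead double of the right-handed trefoil. The knot $D$ has trivial Alexander polynomial, so it is topologically slice \cite[Section 11.7]{FQ}. Moreover $\tau(D)=1$ by \cite{He}. Hence $J$ is topologically slice and $\tau(J)=2$.

\begin{theorem}\label{thm:main}
For every $n\ge2$ the group $\TT(n)$ contains a free group of infinite rank, no non-trivial element of which is $\Z_2$-slice.
\end{theorem}
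\begin{proof}
The string links $A$ and $B$ lie in $\TT(2)$ by Lemma~\ref{lem:topslice}. They freely generate a subgroup with the required property by Theorem~\ref{thm:free}. For $n>2$ add $n-2$ trivial strands. This defines a homomorphism $\TT(2)\to\TT(n)$, and deleting those strands undoes it. Finally, the commutator subgroup of a free group of rank two is free of infinite rank.
\end{proof}

\section{Applications}\label{sec:applications}

\subsection{String links modulo pure braids}
The quotient of $\CC(n)$ by the normal closure of the pure braid group is non-abelian by \cite{Ku}, and non-solvable by \cite{DF}.

\begin{corollary}
For $n\ge2$ the image of $\TT(n)$ in this quotient contains a free group of infinite rank.
\end{corollary}
\begin{proof}
Deleting all but the first two strands sends pure braids to powers of the full twist, which is central in $\CC(2)$. So the normal closure of the pure braid group is sent into the center of $\CC(2)$. A non-abelian free subgroup of $\CC(2)$ meets the center trivially.
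\end{proof}

\subsection{Homology cylinders}
Let $\Sigma$ be a compact connected oriented surface. A \emph{homology cylinder} over $\Sigma$ is a compact three-manifold $M$ with an identification $\partial M=\partial(\Sigma\times I)$ such that the inclusions of $\Sigma\times\{0\}$ and $\Sigma\times\{1\}$ induce isomorphisms on homology. Up to smooth, respectively topological, homology cobordism relative to the boundary, homology cylinders form groups $\HH^{\mathrm{smooth}}(\Sigma)$ and $\HH^{\mathrm{top}}(\Sigma)$; see \cite{JL,CFK}.

\begin{theorem}\label{thm:cylinders}
Suppose that $\partial\Sigma\neq\emptyset$ and that $\Sigma$ is not a disk, an annulus or a once-punctured torus. Then the kernel of $\HH^{\mathrm{smooth}}(\Sigma)\to\HH^{\mathrm{top}}(\Sigma)$ contains a free group of infinite rank.
\end{theorem}
\begin{proof}
Let $\Pi$ be the pair of pants obtained from $D^2$ by removing small open disks around $0$ and $\frac12$. By the hypothesis, $\Sigma$ is the union of $\Pi$ and some one-handles. The exterior of a $2$-string link $\sigma$, with both strands given the zero framing, is a homology cylinder over $\Pi$. Extend it by a product to a homology cylinder $M(\sigma)$ over $\Sigma$. The exterior of a concordance is a homology cobordism. So $M$ defines a homomorphism $\CC(2)\to\HH^{\mathrm{smooth}}(\Sigma)$, which sends $\TT(2)$ into the kernel in question. By Theorem~\ref{thm:main} it suffices to show that if $M(\sigma)$ is smoothly homology cobordant to $\Sigma\times I$, then $\sigma$ is $\Z_2$-slice.

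Enlarge $D^2\times I$ to a bigger cylinder $Z$, and prolong the two strands of $\one$ vertically. The manifold $\Sigma\times I$ is the union of $\Pi\times I$ and three-dimensional one-handles. The complement in $Z$ of $\Pi\times I$ and of the two strands is connected. Hence the inclusion of $\Pi\times I$ extends to an embedding of $\Sigma\times I$ into the interior of $Z$ that misses the strands. Replacing $\Sigma\times I$ by $M(\sigma)$ turns $(Z,\one)$ into $(Z,\sigma)$. Glue the given homology cobordism to the product of $I$ with the exterior of $\Sigma\times I$ in $Z$. The result is a relative homology cobordism from $Z$ to $Z$, in which the product of the strands with $I$ is a concordance from $\sigma$ to $\one$.
\end{proof}

Homology spheres give central elements of $\HH^{\mathrm{smooth}}(\Sigma)$. So the free group of Theorem~\ref{thm:cylinders} survives in the quotient of the kernel by the homology cobordism group of homology spheres. Our argument does not cover closed surfaces or the three excluded ones.

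\subsection{Strongly invertible knots}
A knot is \emph{strongly invertible} if it is preserved, with its orientation reversed, by a rotation of $S^3$ through $\pi$. The knot cuts the axis of the rotation into two half-axes, and a \emph{direction} is a choice of an oriented half-axis. Directed strongly invertible knots form a group $\widetilde\CC$ under equivariant connected sum, modulo equivariant concordance \cite{Sak,BI}. A knot representing the identity bounds a disk in $B^4$ that is invariant under some smooth involution of $B^4$ extending the rotation.

\begin{theorem}\label{thm:equivariant}
The group $\widetilde\CC$ contains a free group of infinite rank, all of whose elements are equivariantly topologically slice.
\end{theorem}
\begin{proof}
Let $\sigma$ be an axial string link. In the ball complementary to $D^2\times I$, join the two bottom endpoints of $\sigma$ to a vertex $v_0$ and the two top endpoints to a vertex $v_1$. Connect $v_0$ to $v_1$ by an edge $e_0$, all in the standard planar way. We obtain a theta-curve with edges $e_0,e_1,e_2$, where $e_1$ contains the axis. The circle $e_0\cup e_1$ is unknotted. In the double cover of $S^3$ branched along it, the preimage of $e_2$ is a strongly invertible knot $\kappa(\sigma)$. We direct it by the preimage of $e_0$.

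Stacking string links corresponds to the vertex sum of theta-curves, and hence to the equivariant connected sum. A concordance of axial string links that is a product along the axis lifts to an equivariant concordance. This applies to the standard concordance from $\sigma\overline\sigma$ to $\one$. So $w\mapsto\kappa(w)$ is a homomorphism from the free group on $A,B$ to $\widetilde\CC$. It also applies to the locally flat concordances of Lemma~\ref{lem:topslice}, so every $\kappa(w)$ is equivariantly topologically slice. By Theorem~\ref{thm:free} it remains to show that if $\kappa(w)$ is trivial in $\widetilde\CC$, then $w$ is $\Z_2$-slice.

Let $\rho$ be an involution of $B^4$ extending the rotation, and let $G$ be an invariant disk bounded by $\kappa(w)$. By Smith theory \cite[Chapter III]{Br} the fixed set of $\rho$ is a disk $F$, so $X=B^4/\rho$ is a smooth manifold with boundary $S^3$. It is rationally acyclic by the transfer. It is simply connected, because every loop based at the image of a fixed point lifts to a loop. Poincar\'e duality now shows that $X$ is a homology ball.

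The involution acts on $G$ as a reflection, so $G\cap F$ is an arc. In $X$ this arc cuts $F$ into half-disks $F_0$ and $F_1$, which meet $\partial X$ in $e_0$ and $e_1$. The image of $G$ is a third half-disk $F_2$, which meets $\partial X$ in $e_2$ and meets $F$ exactly along the same arc. Push $F_0$ off $F$ by a normal vector field that points into $F_2$ along this arc. Join the push-off to what remains of $F_2$ after a collar of the arc is removed. We get a disk disjoint from $F$, whose boundary is $e_2$ closed up by a parallel copy of $e_0$.

The boundaries of these two disks form the closure of the product of $w$ with some number $m$ of full twists. Since they bound disjoint disks, their linking number is zero. The strands of $w$ have linking number zero, so $m=0$. Hence $w$ is $\Z_2$-slice.
\end{proof}

\subsection{Comparison with the Lewark--Zibrowius formula}\label{sec:comparison}
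Lewark and Zibrowius \cite{LZ} proved an exact counterpart of Theorem~\ref{thm:sandwich} for the Rasmussen invariant over $\Z_2$ and for patterns of winding number zero and wrapping number two. They show that the invariant of a satellite of $J$ equals that of a twisted satellite of the unknot, where the number of twists depends only on $J$. Their formula could replace Theorem~\ref{thm:sandwich} in Section~\ref{sec:plats}. However, the passage to two strands and all our applications rely on Lemma~\ref{lem:invariance}, that is, on invariance under concordance in $\Z_2$-homology cobordisms. The formula of \cite{LZ} does not supply this, whereas for $\tau$ it follows from Theorem~\ref{thm:OS}(c).

\end{document}
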